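\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}

\title{The equivalence of scalar curvature bounds for continuous metrics}
\author{Claude}
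\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a continuous metric on a $3$-manifold satisfies the monotonicity of the Hawking mass, in the sense of M.~Fogagnolo, G.~Gatti and A.~Pluda, if and only if it is a locally uniform limit of smooth metrics with almost nonnegative scalar curvature. The same holds for any continuous lower bound. Hence the inverse mean curvature flow and the Ricci flow define the same scalar curvature bounds.
\end{abstract}
\maketitle

\noindent MSC (2020): 53C21, 53E10, 53E20, 49J45.

\noindent\underline{Keywords}: Hawking mass, continuous metrics, scalar curvature, inverse mean curvature flow, Ricci flow.

\section{Introduction}

Let $M$ be a smooth $3$-manifold with a continuous Riemannian metric $g$, volume measure $\mu$ and perimeter $P$. The weak inverse mean curvature flow (IMCF) of a bounded open set $\Omega$ \cite{HI01,FGP26} is a proper function $u\ge0$, vanishing on $\Omega$, for which there is a vector field $z$ with
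\begin{equation}\label{eq:imcf}
|z|\le1,\qquad \langle z,\nabla u\rangle=|\nabla u|=\dv z\qquad\text{on }M\smallsetminus\overline\Omega .
\end{equation}
A set has \emph{variational mean curvature} $\varphi$ if it minimizes $P(E)-\int_E\varphi\,d\mu$. Although $g$ has no curvature tensor, its scalar curvature can be bounded from below in several ways.

\begin{definition}[Scalar curvature bounds]\label{def}
Let $f\in C^0(M)$. We consider the following conditions.
\begin{itemize}
\item[(H)] \emph{Hawking mass} \cite[Definition 1.1]{FGP26}. Let $\Omega$ be any bounded open set that coincides with its set of points of density one, has connected boundary, and has continuous variational mean curvature $\varphi$. Then its IMCF belongs to $W^{1,3}_{\rm loc}\cap L^\infty_{\rm loc}$ and, for all $t\ge0$,
\begin{equation}\label{eq:H}
32\pi(e^{t/2}-1)-\int_{\{u<t\}}e^{u/2}|\nabla u|^3d\mu-\int_0^t\!\!\int_{\{u<s\}}fe^{u/2}|\nabla u|\,d\mu\,ds\ge t\Big(16\pi-\int_{\partial\Omega}\varphi^2d\sigma\Big).
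\end{equation}
\item[(A)] \emph{Approximation}. On every relatively compact open set, $g$ is a uniform limit of smooth metrics $g_j$ with $R_{g_j}\ge f-1/j$.
\item[(RF)] \emph{Ricci flow}. Embed a neighborhood of a compact set $A$ in a closed $3$-manifold and extend $g$ continuously. Then the Ricci--DeTurck flow of $g$ satisfies $\liminf_{t\to0}\min_A(R_{g_t}-f)\ge0$.
\end{itemize}
\end{definition}

Condition (A) goes back to M.~Gromov \cite{Gro14}, who proved that it reduces to $R_g\ge f$ for smooth $g$. R.~Bamler \cite{Bam16} reproved this by Ricci flow, and (RF) is the locally uniform version of the notion then introduced by P.~Burkhardt-Guim \cite{Bur19}. Both conditions refer to smooth metrics. Condition (H), proposed by M.~Fogagnolo, G.~Gatti and A.~Pluda, involves $g$ alone. It is an integrated form of Geroch's monotonicity formula.

These conditions are the hypotheses of the theory of mass in low regularity. G.~Huisken's isoperimetric mass \cite{Hui09} and the isocapacitary masses \cite{Jau23,BFM23} make sense for continuous metrics. L.~Benatti's note on their equivalence \cite{Ben25} uses the curvature through the Hawking mass and indicates continuous metrics as the next setting to explore. In that setting the theory is at present divided. The results on isoperimetry and positive mass of \cite{AFNP24,MY26} assume (A), the $C^0$ mass of \cite{Bur24} is built on the Ricci flow, and the isoperimetric Penrose inequality of \cite{FGP26} assumes (H).

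Clearly (RF) implies (A), and (A) implies (H) by the stability theorem of \cite{FGP26}. Does the Hawking mass retain enough information to go back? Its derivative contains the scalar curvature plus nonnegative quadratic terms. For a smooth metric these terms disappear on small spheres. For a continuous metric they may be present at every scale, and could hide negative curvature.

\begin{center}
\fbox{\parbox{.84\textwidth}{\centering\itshape As in \cite{FGP26}, $(M,g)$ is always a connected, oriented, complete, noncompact $3$-manifold without boundary, with $H_2(M;\mathbb Z)=0$ and a Euclidean isoperimetric inequality.}}
\end{center}

We show that no negative curvature can be hidden.

\begin{theorem}\label{thm:main}
For every continuous metric $g$ and every $f\in C^0(M)$, the conditions \textup{(H)}, \textup{(A)} and \textup{(RF)} are equivalent.
\end{theorem}

No modulus of continuity or Sobolev regularity is assumed. In particular, everything known under (A) holds under (H). For instance, the theorem of L.~Mazurowski and X.~Yao \cite[Theorem 1]{MY26}, which is the statement below with (A) in place of (H), gives a positive mass theorem with rigidity.

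\begin{corollary}
Let $g$ be a continuous metric on $\R^3$ with $|g-\delta|=O(|x|^{-a})$, $a>1/2$, satisfying \textup{(H)} with $f=0$. Then its harmonic mass is nonnegative, and it vanishes only if $(\R^3,d_g)$ is isometric to Euclidean space.
\end{corollary}

We have to prove that (H) implies (RF). In Section \ref{sec:entropy} we turn \eqref{eq:H} into an upper bound for a logarithmic Sobolev entropy. In Section \ref{sec:charts} we measure the roughness of $g$ at each scale and choose charts that realize it. In Section \ref{sec:gain} we expand the entropy and the Ricci flow to second order in these charts. The quadratic terms produced by the Ricci flow turn out to exceed those in Geroch's formula, and the surplus absorbs the errors. In Section \ref{sec:end} we average over points and scales and conclude.

\section{The Hawking mass controls an entropy}\label{sec:entropy}

From now on we assume (H) and fix $x_0\in M$ and $\kappa<f(x_0)$. Take coordinates with $g(x_0)=\delta$ and balls $U\Subset U'$ centered at $x_0$. If $U'$ is small, then $f\ge\kappa$ on $U'$ and $g|_{U'}$ extends to a continuous metric on a flat torus with $|g-\delta|\le\varepsilon_0$, a small absolute constant. We also regard the extension as a periodic metric on $\R^3$. Its Ricci--DeTurck flow $g_t$ with background $\delta$ converges uniformly to $g$ and has $|\partial^mg_t|\le C_mt^{-m/2}$ \cite{Sim02,KL12}. Interpolation with the uniform continuity of $g$ gives the first of the relations
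\begin{equation}\label{eq:flow}
t^{m/2}|\partial^mg_t|=o(1)\quad(m\ge1),\qquad (\partial_t-g_t^{ij}\partial_i\partial_j)R=2|\Ric|^2 ,
\end{equation}
the second being the evolution of the scalar curvature $R(x,t)$. The symbol $o(1)$ denotes quantities tending to zero with $t$, uniformly in the other variables. We set
\[
\rho(x,t)=\sup_{B_{\sqrt t}(x)}\big(t|R|+t^{3/2}|\partial R|+t^2|\partial_tR|\big)(\cdot,t).
\]
Condition (H) enters only through the next lemma.

\begin{lemma}\label{lem:radius}
There are $s_*,C>0$ such that, for every $x\in U$ and every small $\varepsilon$, there are a number $r_0\in[\varepsilon/C,C\varepsilon]$, a function $r\ge r_0$ in $W^{1,3}_{\rm loc}(M)$ and a vector field $z$ with the following properties. Here $q=|\nabla r|$ and $0<s\le s_*$.
\begin{enumerate}
\item $|z|\le1$, $\langle z,\nabla r\rangle=q$ and $\dv(r^{-2}z)=0$ outside $B_{C\varepsilon}(x)$.
\item $P(\{r<s\})=4\pi s^2$ for almost every $s>r_0$.
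\item $\{r<s\}\subset B_{Cs}(x)\subset U'$.
\item $\int_{\{r<s\}}r^{-2}q(1-q^2)\,d\mu\ge\frac{2\pi}9\kappa s^3-C\sqrt\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_0$ be a continuous radial function on $\R^3$, strictly decreasing in $B_1$ and zero outside, so large that $P(E)-\int_E\varphi_0$ takes negative values. By symmetrization, the minimizers are centered balls. Transplant $\varphi=\varepsilon^{-1}\varphi_0(\cdot/\varepsilon)$ around $x$ using the scalar product $g(x)$. Let $\Omega$ be the set of points of density one of a minimizer in $M$, which exists by the isoperimetric inequality.

By the usual density estimates, $\Omega$ is open, its volume and perimeter are comparable to $\varepsilon^3$ and $\varepsilon^2$, and every component of $\Omega$ or of its exterior has volume at least $c\varepsilon^3$. Every component of $\Omega$ meets the support of $\varphi$, so $\Omega\Subset B_{C\varepsilon}(x)$. As $\varepsilon\to0$, the rescaled sets subconverge to a ball, with convergence of perimeters. The perimeter is additive over components, while a ball and its complement are indecomposable. Hence $\Omega$ and its exterior are connected for small $\varepsilon$, and so is $\partial\Omega$, because $\R^3$ is unicoherent. Thus (H) applies to $\Omega$, and $\int_{\partial\Omega}\varphi^2\le C$.

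Let $u,z$ solve \eqref{eq:imcf}, see \cite[Theorem 1.5]{FGP26}, and put $E_t=\{u<t\}$. The field $e^{-u}z$ is divergence free. Calling $4\pi r_0^2$ its flux, we get $P(E_t)=4\pi r_0^2e^t$ for almost every $t>0$. The bound $|z|\le1$ gives $r_0\le C\varepsilon$, and the isoperimetric inequality gives $r_0\ge\varepsilon/C$. So $r=r_0e^{u/2}$ satisfies (1) and (2).

For (3) we follow K.~Xu \cite{Xu24}. Suppose that a metric ball $B_a(x)$ contains $\overline\Omega\cup E_{t_0}$, and let $t_0<t<t_0+1$. For almost all $a$ and $t$, the divergence theorem bounds $P(E_t;M\smallsetminus B_a)$ by $e$ times the area of $E_t\cap\partial B_a$. Then $m(a)=\mu(E_t\smallsetminus B_a)$ satisfies $m^{2/3}\le-Cm'$, so it vanishes once $a$ has increased by $C\mu(E_t)^{1/3}\le Cr_0e^{t/2}$. Iteration gives (3). Finally, (4) is \eqref{eq:H} multiplied by $r_0/8$, with $s=r_0e^{t/2}$ and $f\ge\kappa$.
\end{proof}

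Fix a small $t_*>0$. Given $\tau\ll t_*$, apply the lemma with $\varepsilon=\tau^{100}$. We use the same $r$ for all $x$ in each cube of a grid of size $\varepsilon$, so that everything below is measurable in the \emph{pole} $x$. For $\tau^4\le t\le t_*$ put
\[
\ell=\frac{r^2}{4t},\qquad \gamma=(4\pi t)^{-3/2}e^{-\ell},\qquad Z=\int\gamma\,d\mu,\qquad v=\sqrt{\gamma/Z},\qquad V[\theta]=\int\theta\,(q-1)^2\gamma\,d\mu .
\]
It is understood that $\sqrt\gamma$ is cut off between $r=s_*/2$ and $r=s_*$. This cutoff and the positivity of $r_0$ cause errors $O(t^{10})$, which we omit. Define the entropy and the set where $r$ grows too slowly,
\[
\cW=\int\big(4t|\nabla v|^2-v^2\log v^2\big)d\mu-3-\tfrac32\log4\pi t,\qquad \cB=\{q<\tfrac78,\ \tfrac1{10}\le\ell\le100\},
\]
and let
\[
\cN(x,t)=\cW+tR(x,t)-\tfrac12V[\ell\,1_{\cB}]+\tfrac1{20}V[1].
\]
We average over scales by
\[
I_\tau[F]=\int_{\tau^4}^{t_*}\omega(t/\tau)F(t)\frac{dt}t,\qquad\omega(s)=\min\{s^{1/2},s^{-5/4}\}.
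\]

\begin{proposition}\label{prop:test}
The quantities $Z-1$, $\cW$ and $V[1+\ell]$ are $o(1)$. If $t_*$ is small, then uniformly in $x\in U$
\begin{equation}\label{eq:test}
I_\tau\big[\cN-o(1)(|\cN|+\rho)\big]\le I_\tau\big[t(R-\kappa)\big]+O(\tau^{5/4}).
\end{equation}
\end{proposition}

\begin{proof}
By (2) and the coarea formula, $\int q\gamma\,d\mu=1$ and $\int\ell q\gamma\,d\mu=3/2$. Setting $T=\int q(1-q^2)\gamma\,d\mu$, we obtain
\begin{equation}\label{eq:TW}
T=2(Z-1)-V[q+2],\qquad Z\cW=V[\ell]-3(Z-1)+Z\log Z .
\end{equation}
By (2), (3) and the continuity of $g$, the volume of $\{r<s\}$ is at most $\frac{4\pi}3s^3+o(s^3)$. Together with (4) and the identity $(q-1)^2(q+2)=q^3-q+2(1-q)$, this gives
\[
\int_{\{r<s\}}r^{-2}(q-1)^2(q+2)\,d\mu\le o(s)+C\sqrt\varepsilon .
\]
Hence $V[1+\ell]=o(1)$. As $Z-1=\int(1-q)\gamma\,d\mu$, we have $|Z-1|\le CV[1]^{1/2}$. Now \eqref{eq:TW} yields $\cW=o(1)$ and
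\begin{equation}\label{eq:TN}
tR-T=\cN+V\big[q+2-\ell+\tfrac12\ell\,1_\cB-\tfrac1{20}\big]+o(1)\big(|\cN|+\rho+V[1+\ell]\big).
\end{equation}

We have $\ell\gamma=t\partial_t\gamma+\frac32\gamma$, $\ell^2\gamma=t\partial_t(\ell\gamma)+\frac52\ell\gamma$ and $-s\omega'\le\frac54\omega$. Integration by parts gives, at each point,
\[
I_\tau[\ell\gamma]\le\tfrac{11}4I_\tau[\gamma],\qquad I_\tau[\ell^2\gamma]\le11\,I_\tau[\gamma],
\]
up to boundary terms at $t_*$, whose total contribution is $O(\tau^{5/4})$. Recall that $q$ does not depend on $t$. Where $q\ge7/8$, the resulting mean of $q+2-\ell+\frac12\ell1_\cB$ is at least $1/8$. Elsewhere it is at least $2-\frac{11}8-\frac12(\frac1{10}+\frac{11}{100})>\frac12$. So for small $t_*$ the terms with $V$ in \eqref{eq:TN} contribute at least $-O(\tau^{5/4})$ to $I_\tau$.

It remains to show $I_\tau[T]\ge I_\tau[\kappa t]-O(\tau^{5/4})$. The formula for $T$ makes sense for all $t>0$, and
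\[
\int_0^tT(t')\frac{dt'}{\sqrt{t'}}=\frac4{(4\pi)^{3/2}}\int r^{-2}q(1-q^2)e^{-r^2/4t}d\mu\ge\tfrac23\kappa t^{3/2}-C\sqrt\varepsilon
\]
by (4), since $e^{-r^2/4t}$ decreases in $r$. The function $t^{-1/2}\omega(t/\tau)1_{\{t<t_*\}}$ is nonincreasing, so we may superpose these inequalities. As $T\le1$, discarding $t<\tau^4$ costs $O(\tau^{3/2})$.
\end{proof}

\section{Almost isometric charts}\label{sec:charts}

Let $g^{x,t}$ be the metric $t^{-1}g$ in the coordinates $y\mapsto x+\sqrt t\,g(x)^{-1/2}y$. We measure its roughness by the energy of non-Euclidean elasticity (see \cite{LP11}),
\[
E(x,t)=t^2+\inf_{\Psi\in H^1_{\rm loc}(\R^3;\R^3)}\int\dist^2\big(d\Psi\,(g^{x,t})^{-1/2},SO(3)\big)\,\varpi\,dy,\qquad\varpi=(1+|y|)^{-20}.
\]
Then $E=o(1)$, and $E(x',t')$ is comparable to $E(x,t)$ when $t'\asymp t$ and $|x-x'|\le C\sqrt t$.

A \emph{chart at $(x,t)$} is a diffeomorphism $\Phi$ of $\R^3$ with $\Phi(0)=0$, bounded derivatives of every positive order, and $\sup\dist(d\Phi,SO(3))=o(1)$. We write $\Phi_*g^{x,t}=\delta+h$. Thus $|h|\le C\varepsilon_0$ everywhere and $|h|=o(1)$ on $B_{t^{-1/4}}$.

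\begin{proposition}\label{prop:chart}
There are charts with $\int|h|^2\varpi\,dy\le CE(x,t)$.
\end{proposition}

\begin{proof}
We combine a Whitney extension with the rigidity theorem of G.~Friesecke, R.~D.~James and S.~M\"uller \cite{FJM02}: on a ball, the $L^2$ distance of a gradient from a suitable constant rotation is at most $C$ times the $L^2$ norm of its distance from $SO(3)$.

Choose $\lambda=o(1)$ with $E\le\lambda^3$ and $|g^{x,t}-\delta|\le\lambda$ on $B_{20t^{-1/4}}$. Let $L=\min\{t^{-1/4},(\lambda^2/E)^{1/17}\}$. Take $\Psi$ whose integrand $D^2\varpi$ has integral at most $E$. Let $G$ be the closed set of points $y\in\overline B_L$ such that the mean of $D^2$ on $B_a(y)$ is at most $C_1\lambda^2$ for all $a\le10L$. If $C_1$ is large, this condition holds automatically for $a\ge(1+|y|)/2$. On smaller balls $\varpi$ is comparable to a constant, so the maximal inequality gives $\int_{B_L\smallsetminus G}\varpi\le CE/\lambda^2$. In particular $G\neq\varnothing$.

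For every such ball $B_a(y)$ with $y\in G$, there is a rigid motion $A$ for which $|d\Psi-dA|^2+a^{-2}|\Psi-A|^2$ has mean at most $C\lambda^2$. To each Whitney cube $Q$ of $\R^3\smallsetminus G$ assign the motion $A_Q$ of the ball of radius $\min\{\operatorname{diam}Q,L\}$ centered at a nearest point of $G$. On $Q$, it differs from the motions of the adjacent cubes by at most $C\lambda\operatorname{diam}Q$. Put $\Phi=\Psi$ on $G$, and glue the $A_Q$ with the Whitney partition of unity elsewhere. Then $\Phi$ is Lipschitz, $d\Phi=d\Psi$ almost everywhere on $G$, and $\dist(d\Phi,SO(3))\le C\lambda$. Its energy is at most
\[
E+C\lambda^2(E/\lambda^2+L^{-17})+Ct^{17/4}\le CE .
\]
By the rigidity theorem again, a fine mollification keeps both bounds. It is a global diffeomorphism by Hadamard's theorem, and we translate it to fix the origin.
\end{proof}

Write $R'(h)=\partial_i\partial_jh_{ij}-\Delta\tr h$, $\Ric'(h)$ and $\Rm'(h)$ for the linearized curvatures, and $\Gamma_s$ for the Euclidean heat kernel. Set
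\[
\mathbf L=L^2(e^{-|y|}dy),\qquad h^p=h(p+\cdot),\qquad\|h\|_p^2=t^3+\|h^p\|_{\mathbf L}^2 .
\]
Below, $|p|\le Ct^{-1/8}$. The region where $h$ is not $o(1)$ then contributes only $O(t^{10})$ to all integrals.

\begin{lemma}\label{lem:deturck}
There is a bounded quadratic form $\mathcal R$ on $\mathbf L$ with the following property. If $x'$ has coordinate $p$ in a chart at $(x,t)$ and $|\bar p-p|=o(1)$, then
\begin{equation}\label{eq:Rexp}
tR(x',t)=e^\Delta R'(h)(\bar p)+\mathcal R(h^{\bar p})+o(1)\big(\|h\|_p^2+\rho(x',t)\big).
\end{equation}
Moreover, $t^{2+m}|\nabla^m\Ric|^2\le C_mE$.
\end{lemma}

\begin{proof}
Let $\delta+h_s$ be the Ricci--DeTurck flow of $\delta+h$. It is isometric to the rescaled flow of $g$: this is uniqueness of the Ricci flow for smooth data, and it extends to continuous data by approximation, see \cite{Bur19}. Near $p$ both DeTurck vector fields have size $o(1)s^{-1/2}$, so the isometries differ from $\Phi$ by $o(1)$. Thus $tR(x',t)$ is the scalar curvature of $\delta+h_1$ at $\bar p$, up to $o(1)\rho(x',t)$.

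Translate $\bar p$ to the origin. The flow has the form
\[
(\partial_s-\Delta)h_s=\partial\big(A(h_s)\partial h_s\big)+B(h_s)(\partial h_s,\partial h_s),\qquad A(0)=0 .
\]
Testing with $h_se^{-|y|}$ gives $\sup_{s\le1}\|h_s\|^2_{\mathbf L}+\int_0^1\|\partial h_s\|_{\mathbf L}^2\,ds\le C\|h\|_p^2$. Since $h_s$ and $e^{s\Delta}h$ are pointwise $o(1)$, the same test bounds these norms of $h_s-e^{s\Delta}h$ by $o(1)\|h\|_p^2$. For $s\ge1/2$, interior estimates give corresponding pointwise bounds for all derivatives. With Proposition \ref{prop:chart}, they prove the last assertion.

In Duhamel's formula for the derivatives of $h_1$ at the origin, keep the quadratic part of the nonlinearity and replace $h_s$ by $e^{s\Delta}h$. We obtain bounded quadratic forms of $h$, with error $o(1)\|h\|_p^2$. Here the energy bounds are used for $s\le1/2$ and the pointwise bounds for $s\ge1/2$. Substitution in the formula for the scalar curvature gives \eqref{eq:Rexp}.
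\end{proof}

\section{The Ricci flow gains more than the Hawking mass}\label{sec:gain}

Let $\overline F(x,t)$ be the mean of $F(x+\sqrt t\,y,t)$ over $|y|\le t^{-1/8}$ with weight $e^{-|y|}$. This section is devoted to the main estimate.

\begin{proposition}\label{prop:gain}
There are $\Lambda\ge4$ and $c,C>0$ such that, locally uniformly in $x\in U$,
\begin{align}
\cN(x,t)&\ge-CE(x,t)-o(1)\rho(x,t),\label{eq:crude}\\
\overline\cN(x,t)&\ge c\big(E(x,t)-\Lambda^{-3}E(x,\Lambda^2t)\big)-o(1)\overline\rho(x,t).\label{eq:gain}
\end{align}
\end{proposition}

In a chart, where the scale is one and $v$ is rescaled accordingly, the entropy $\cW$ equals
\[
\cJ(h,v)=\int\big(4|\nabla v|^2_{\delta+h}+F(v)\big)d\mu_{\delta+h}-1,\qquad F(v)=-v^2\log v^2-(2+\tfrac32\log4\pi)v^2 .
\]
The function $v_0=\sqrt{\Gamma_1}$ is a critical point of $\cJ(0,\cdot)$, with value zero. In the formal expansion of $\cJ(h,v_0+w)$, the linear term is $-e^\Delta R'(h)(0)$. The quadratic term is
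\[
\cJ_2(h,w)=\int\big(4|\nabla w|^2+a_0w^2\big)dy+\dots,\qquad a_0=\tfrac14|y|^2-5,
\]
where the dots stand for integrals of $hw$, $h\nabla w$ and $h^2$ against coefficients with Gaussian decay. Let $\|w\|_X^2=\int|\nabla w|^2+(1+|y|^2)w^2$. The eigenvalues of $-4\Delta+a_0$ are $-2,0,2,\dots$, and the first two eigenspaces are spanned by $v_0$ and by the $\partial_iv_0$. Hence $\cJ_2(h,\cdot)$ has a unique minimizer $w_h$ under the constraints
\begin{equation}\label{eq:constraints}
\int w\,\partial_iv_0=0,\qquad4\int wv_0=-\int v_0^2\tr h .
\end{equation}
It is linear in $h$. By its Euler--Lagrange equation, for every fixed ball $B$,
\begin{equation}\label{eq:wh}
\|(1+|y|)w_h\|_X\le C\|h\|_{\mathbf L},\qquad\|\nabla w_h\|_{L^4(B)}\le C\big(\|h\|_{L^4(2B)}+\|h\|_{\mathbf L}\big).
\end{equation}
The linear terms of $\cW$ and $tR$ cancel. What remains is the bounded quadratic form on $\mathbf L$
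\[
\cH(h)=\cJ_2(h,w_h)+\mathcal R(h).
\]
The next lemma makes this precise by a local stability analysis in the manner of \cite{BE91}.

\begin{lemma}\label{lem:expansion}
Consider a pole with coordinate $p$ in a chart. There is $\bar p=p+o(1)$ such that $w=v(\bar p+\cdot)-v_0$ satisfies
\[
\cN\ge\cH(h^{\bar p})+c\|w-w_{h^{\bar p}}\|_X^2+\tfrac1{20}V[1]-o(1)\big(\|h\|_p^2+\rho\big).
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:radius}(3) gives $v\le(1+o(1))v_0(0)e^{-c|y-p|^2}$. By Proposition \ref{prop:test}, $v$ is asymptotically optimal in the Euclidean logarithmic Sobolev inequality, whose optimizers at this scale are the translates of $v_0$ \cite{Car91}. The Gaussian bound provides compactness and excludes every center but $p$. Hence $\|v(p+\cdot)-v_0\|_X=o(1)$. The implicit function theorem yields $\bar p$ with $\int w\,\partial_iv_0=0$. Translate $\bar p$ to the origin and let $\Xi=\|h\|_p+\|w\|_X=o(1)$.

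Write $F(v)-F(v_0)-F'(v_0)w=aw^2$, with $a=\int_0^1(1-s)F''(v_0+sw)\,ds$. Since $(1-s)v_0\le v_0+sw\le Ce^{-c|y|^2}$, we have $c|y|^2-C\le a\le C(1+|y|^2)$. Also, $a\to a_0$ locally in measure. Expanding in $h$, we get
\[
\cW=-e^\Delta R'(h)(0)+\cJ_2(h,w)+\int(a-a_0)w^2+o(1)\Xi^2 .
\]
As $v$ has unit norm, $w$ satisfies \eqref{eq:constraints} up to $O(\Xi^2)$. So $w=w_h+w'+O(\Xi^2)v_0$, with $w'$ orthogonal to $v_0$ and $\partial_iv_0$. By \eqref{eq:wh} and the Sobolev inequality, the terms of $\int(a-a_0)w^2$ containing $w_h$ are $o(1)\Xi^2$. With \eqref{eq:Rexp},
\[
\cW+tR=\cH(h)+\int\big(4|\nabla w'|^2+aw'^2\big)+o(1)(\Xi^2+\rho).
\]

The set $\cB$ lies in a fixed ball, and $|\cB|\le CV[\ell1_\cB]=o(1)$. We claim that, for small $t$,
\[
\int\big(4|\nabla w'|^2+aw'^2\big)\ge c\|w'\|_X^2+3\int_\cB|\nabla w'|^2 .
\]
Along any sequence $t\to0$, normalize $\|w'\|_X=1$ and pass to a subsequence with $w'=\bar w+w''$ and $w''\rightharpoonup0$. The left side is at least $c\|\bar w\|_X^2+4\int|\nabla w''|^2+c\int(1+|y|^2)w''^2-o(1)$. On the other hand, $\int_\cB|\nabla w'|^2\le\int|\nabla w''|^2+o(1)$. The claim follows.

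Finally, $\ell(q-1)^2v^2=4(|\nabla v|_g-rv/4)^2$. On $\cB$ the function $r$ is bounded above and below, so $\big||\nabla v|_g-rv/4\big|\le|\nabla w|+C|w|+o(1)$ there. By \eqref{eq:wh} and $|h|=o(1)$, the $L^4(\cB)$ norms of $\nabla w_h$ and $w$ are $o(1)\Xi^{1/2}$. H\"older's inequality gives
\[
V[\ell1_\cB]\le5\int_\cB|\nabla w'|^2+o(1)\big(|\cB|+\Xi^2\big).
\]
Absorbing $|\cB|$ on the left and using $\Xi\le C(\|w'\|_X+\|h\|_p)$, we conclude.
\end{proof}

The sign of $\cH$ comes from G.~Perelman's entropy formula.

\begin{lemma}\label{lem:linear}
If $h\in C_c^\infty$ and $R'(h)=0$, then
\[
\cH(h)\ge2\int_0^1s\int|\Ric'(e^{s\Delta}h)|^2\,\Gamma_{1-s}\,dy\,ds .
\]
\end{lemma}

\begin{proof}
Let $\sigma=1-s$. Along the flow of $\delta+\lambda h$, let $d\nu_s=(4\pi\sigma)^{-3/2}e^{-\phi}d\mu_s$ be the conjugate heat kernel based at $(0,1)$. Let $v_\lambda^2$ be its density at $s=0$, and set
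\[
S=\Ric+\nabla^2\phi-\frac g{2\sigma},\qquad\Pi=\sigma(2\Delta\phi-|\nabla\phi|^2+R)+\phi-3 .
\]
By \cite[\S\S3, 9]{Per02}, $\Pi\le0$ and $\cJ(\lambda h,v_\lambda)+\int R\,d\nu_0=\int\Pi\,d\nu_0=-2\iint\sigma|S|^2d\nu_s\,ds$. Using also the evolution of $R$, we get
\begin{equation}\label{eq:perelman}
\cJ(\lambda h,v_\lambda)+R(0,1)=2\int_0^1\!\!\int\big(|\Ric|^2-\sigma|S|^2\big)d\nu_s\,ds .
\end{equation}
A dot will denote $\partial_\lambda$ at $\lambda=0$. Then $\dot R=0$ by assumption, and $\dot\Pi=0$ because $\Pi\le0$ with equality at $\lambda=0$. The Euler--Lagrange equation of $\cJ$ is $\Pi=R$ at $s=0$, so $\dot v$ is a critical point of $\cJ_2(h,\cdot)$. It satisfies the second condition in \eqref{eq:constraints}. Hence it differs from $w_h$ by a combination of the $\partial_iv_0$, which does not change $\cJ_2$. The coefficient of $\lambda^2$ in \eqref{eq:perelman} is therefore
\[
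\cH(h)=2\int_0^1\big(\|\dot\Ric\|^2-\sigma\|\dot S\|^2\big)ds,
\]
with norms in $L^2(\Gamma_\sigma)$. It remains to show that $\|\dot S\|\le\|\dot\Ric\|$.

Regard $S$ as a vector-valued $1$-form and $\Rm$ as a closed tensor-valued $2$-form. With $\dv_\phi=e^\phi\dv e^{-\phi}$, the Bianchi identities give $\dv_\phi S=\nabla\Pi/2\sigma$ and $dS=\pm\dv_\phi\Rm$. Thus, for the Gaussian weight,
\[
\dv_\phi\dot S=0,\qquad d\dot S=\pm\dv_\phi\dot\Rm,\qquad d\dot\Rm=0 .
\]
Expand in Hermite polynomials. The operator $d$ lowers the degree by one, and $\dv_\phi$ raises it by one. For an $m$-form $\alpha$ of Hermite degree $n$, the Weitzenb\"ock formula reads, in full tensor norms,
\[
\tfrac1{m+1}\|d\alpha\|^2+m\|\dv_\phi\alpha\|^2=\tfrac{n+m}{2\sigma}\|\alpha\|^2 .
\]
It follows that $\dot S_0=\dot S_1=0$ and $\|\dot S_n\|^2=\frac n{4(n+1)}\|\dot\Rm_{n-2}\|^2$. In dimension three, $\dot R=0$ implies $|\dot\Rm|^2=4|\dot\Ric|^2$, and we are done.
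\end{proof}

The condition $R'(h)=0$ will be forced by the divergence-free field of Lemma \ref{lem:radius}(1), used for all poles at once.

\begin{proof}[Proof of Proposition \ref{prop:gain}]
Proposition \ref{prop:chart} and Lemma \ref{lem:expansion} give \eqref{eq:crude}. For \eqref{eq:gain}, take the chart of Proposition \ref{prop:chart} at $(x,\Lambda^2t)$ and dilate it by $\Lambda$. This is a chart at $(x,t)$ with
\begin{equation}\label{eq:beta}
\Lambda^{-3}\int|h|^2\varpi(y/\Lambda)\,dy\le C\beta^2,\qquad\beta^2=E(x,\Lambda^2t).
\end{equation}
The constants $\Lambda$ and $c$ will be fixed in Step 3. Suppose that \eqref{eq:gain} fails along a sequence $(x_j,t_j)$, $t_j\to0$, with a fixed positive number in place of $o(1)$. Put $\Xi(p)^2=\|h\|_p^2+\|w\|_X^2+V[1]$ for the pole $p$. Since $E(x,t)\le C_\Lambda\beta^2$, Lemma \ref{lem:expansion} shows that $\overline\rho$ and $\overline{\Xi^2}$ are $O(\beta^2)$. We may assume that $k_j=h/\beta$ converges weakly in $L^2_{\rm loc}$ to a tempered field $k$.

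\smallskip
\emph{Step 1: $R'(k_j)\to0$ in $H^{-2}_{\rm loc}$.} By \eqref{eq:Rexp}, $e^\Delta R'(h)=O(\beta^2)$ in $L^1_{\rm loc}$. So $e^\Delta R'(k)=0$, and hence $R'(k)=0$. Passing to a subsequence, let $\mathfrak m$ be the microlocal defect measure of $k_j-k$ on $\R^3\times\mathbb S^2$ \cite{Tar90,Ger91}. Up to sign, the symbol of $R'$ is $\sigma_\xi(k)=\tr k-k(\xi,\xi)$, for $|\xi|=1$. We must show that the nonnegative measure $\mathfrak s=\sigma_\xi\,\mathfrak m\,\sigma_\xi^*$ vanishes.

By Fatou's lemma, $b(p)=\liminf\Xi(p)^2/\beta^2$ is locally integrable. Fix $p$ with $b(p)<\infty$ and a subsequence realizing it. We work on the annulus $1<|y-p|<2$, and denote by $\nu$ the radial direction from $\bar p$. There the field $X=\sqrt{\det g}\,r^{-2}z$ is bounded and has zero Euclidean divergence. Moreover, $r$ is a function of $\sqrt Z\,v$, and $z=-\nabla v/|\nabla v|_g$ wherever $\nabla v\ne0$. Taylor's formula gives
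\[
X=\frac\nu{|y-\bar p|^2}\Big(1+\tfrac12\sigma_\nu(h)\Big)+X_1+X_2+X_3 ,
\]
where $X_1$ is a combination of $w$ and $Z-1$ with smooth coefficients, $X_2\perp\nu$ with $\|X_2\|_{L^2}\le C\Xi(p)$, and
\[
|X_3|\le C\min\big\{1,\ |h|^2+w^2+|\nabla w|^2+(Z-1)^2\big\}.
\]

Let $\chi$ be a fixed radial cutoff for the annulus, let $\vartheta>0$, and split $\xi=\xi_\nu\nu+\xi^\top$ with respect to the limiting center $p$. Test $\dv X=0$ with $\beta^{-1}\phi_j$. Here $\phi_j$ is obtained from $k_j-k$ by a pseudodifferential operator, localized in the annulus, with principal symbol
\[
-i\chi^2|y-p|^2\,\frac{\xi_\nu}{|\xi^\top|^2+\vartheta^2|\xi|^2}\,\sigma_{\xi/|\xi|}.
\]
The leading term of $X$ is divergence free. The term $X_1$ disappears in the limit, since $X_1/\beta$ is precompact in $L^2$ and $\nabla\phi_j\rightharpoonup0$. So does $X_3$: indeed $X_3/\beta\rightharpoonup0$ in $L^2$, and $\|X_3/\beta\|_{L^{4/3}}\|k_j\|_{L^4}\le C\beta^{1/2}\cdot o(1)\beta^{-1/2}$. Set
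\[
J=\int\chi^2\frac{\xi_\nu^2}{|\xi^\top|^2+\vartheta^2}\,d\mathfrak s .
\]
The tangential gradient of $\phi_j$ has limiting $L^2$ norm at most $CJ^{1/2}$, so $X_2$ contributes at most $C(b(p)J)^{1/2}$. Since $|\sigma_\nu-\sigma_\xi|\le C|\xi^\top|$, the term with $\sigma_\nu(h)$ tends to $J/2$, up to an error of the same size. Hence $J\le Cb(p)$.

Let $\vartheta\to0$ and integrate in $p$ over a large ball. The right side is finite. For each $(y,\xi)$, however, $\int\chi^2\xi_\nu^2|\xi^\top|^{-2}dp=+\infty$, because $\int_0^\pi\cot^2\theta\sin\theta\,d\theta$ diverges. Thus $\mathfrak s=0$.

\smallskip
\emph{Step 2: the lower bound.} There are $k_j'\in C_c^\infty$ with $R'(k_j')=0$ and $\|k_j-k_j'\|_{\mathbf L}\to0$. To see this, fix a large $L$. As $R'(a\delta)=-2\Delta a$, by Step 1 we can achieve $R'=0$ on $B_{3L}$ by adding a multiple of $\delta$ that tends to zero in $L^2$. Now cut off in $B_{2L}\smallsetminus B_L$. The resulting $R'$ is supported in this annulus and annihilates affine functions. Since $R'(k)=\dv\dv(k-(\tr k)\delta)$, two applications of Bogovski\u\i's operator remove it by a correction supported in a slightly larger annulus. By \eqref{eq:beta}, these changes are $O(L^Ce^{-L/4})$ in $\mathbf L$. We mollify and let $L\to\infty$ slowly.

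Lemma \ref{lem:linear} applies to all translates of $k_j'$. By \eqref{eq:beta}, the poles outside a large ball lower $\overline\cN$ by an arbitrarily small multiple of $\beta^2$. Lemma \ref{lem:expansion} thus gives
\begin{equation}\label{eq:G}
\overline\cN\ge\big(c_\Lambda\mathcal G_j-o(1)\big)\beta^2,\qquad\mathcal G_j=\int_0^{1/2}s\int_{B_{4\Lambda}}|\Ric'(e^{s\Delta}k_j')|^2\,dy\,ds .
\end{equation}

\smallskip
\emph{Step 3: $\mathcal G_j$ controls the energy.} For $\phi\in H_0^2(B_{2\Lambda})$, the function $\phi_s=(1-2s\Delta)e^{s\Delta}\phi$ satisfies $\int_0^\infty\|(\partial_s+\Delta)\phi_s\|_{L^2}^2\,ds/s\le C\|\phi\|_{H^2}^2$. Testing the heat equation for $\Ric'(e^{s\Delta}k_j')$ with a cutoff of $\phi_s$, we obtain
\[
\|\Ric'(k_j')\|^2_{H^{-2}(B_{2\Lambda})}\le C_\Lambda\mathcal G_j .
\]
In dimension three, $\Ric'$ determines $\Rm'$. The quantitative Saint-Venant theorem (see \cite{AH21}) bounds the $L^2$ distance from symmetric gradients on a ball by the $H^{-2}$ norm of $\Rm'$. So the orthogonal projection $2\sym\nabla\zeta$ of $h$ onto symmetric gradients in $L^2(B_{2\Lambda})$ satisfies
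\[
\|h-2\sym\nabla\zeta\|_{L^2(B_{2\Lambda})}^2\le(C_\Lambda\mathcal G_j+o(1))\beta^2 .
\]
By Korn's inequality and elliptic estimates, we may assume $\|\nabla\zeta\|_{L^m}+\Lambda^{-1}\|\zeta\|_{L^m}\le C\|h\|_{L^m}$ on $B_{2\Lambda}$, for $m=2,4$.

Use $y+\chi\zeta$ as a competitor for $E(x,t)$, where now $\chi$ cuts off between $B_\Lambda$ and $B_{2\Lambda}$. The nonlinear terms cost $C\int_{B_{2\Lambda}}|h|^4=o(1)\beta^2$. By \eqref{eq:beta}, the region $|y|>\Lambda$ costs $C\Lambda^{-17}\beta^2$. Also $t^2\le\Lambda^{-4}\beta^2$. Therefore
\[
E(x,t)\le\big(C_\Lambda\mathcal G_j+C\Lambda^{-4}+o(1)\big)\beta^2 ,
\]
where $C$ is independent of $\Lambda$, and none of $C,c_\Lambda,C_\Lambda$ depends on the sequence. Fix $\Lambda>\max\{2C,4\}$ and $c=c_\Lambda/C_\Lambda$. With \eqref{eq:G}, we get $\overline\cN\ge c(E-\Lambda^{-3}\beta^2)$ for large $j$, a contradiction.
\end{proof}

\section{The Ricci flow inherits the bound}\label{sec:end}

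We can now establish the local form of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:local}
For every compact $A\subset U$ and every $N$, we have $R(\cdot,t)\ge\kappa-C_{A,N}t^N$ on $A$.
\end{proposition}

Let $K>0$ be a smooth solution of the adjoint equation $\partial_tK+\partial_i\partial_j(g_t^{ij}K)=0$ on the torus, for $0<t\le t_*$. Its integral is constant in time, and
\begin{equation}\label{eq:slow}
\sqrt t\,|\partial\log K|+t|\partial_t\log K|=o(1).
\end{equation}
Indeed, in the gauge of the Ricci flow $e^{-\phi}=K/\sqrt{\det g_t}$ solves the conjugate heat equation, whence
\[
(-\partial_t-\Delta+2\nabla\phi\cdot\nabla)|\nabla\phi|^2\le-4\Ric(\nabla\phi,\nabla\phi)+2\langle\nabla R,\nabla\phi\rangle .
\]
So $m=\max|\nabla\phi|$ satisfies $-m'\le o(1)(m/t+t^{-3/2})$, which gives $\sqrt t\,m=o(1)$. Interior estimates for the system solved by $d\phi$ give $t|\nabla^2\phi|=o(1)$, and \eqref{eq:slow} follows.

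Fix $\eta\in C_c^\infty(U)$ with $0\le\eta\le1$, and set
\[
\psi_t=(\eta^{20}+t^4)K(\cdot,t),\qquad\av F_t=\int F(\cdot,t)\,\psi_t\,dx,\qquad Y(t)=1+t^{-1}\av{E+\rho}_t .
\]
Then $Y\le C/t$. By \eqref{eq:slow}, we have $\sqrt t\,|\partial\log\psi_t|=o(1)$ and
\begin{equation}\label{eq:compare}
\eta^{20}K(\cdot,\tau)\le C\max\{t/\tau,\tau/t\}^{1/8}\,\psi_t .
\end{equation}
If $t\asymp\tau$, then $\eta^{20}K(\cdot,\tau)=(1+o(1))\psi_t+O(t^4)K$. The last term is always negligible, because $E$, $\rho$ and $\cN$ are bounded.

\begin{lemma}\label{lem:average}
Let $\tau_j\to0$ and $Y_j\ge1$ satisfy
\begin{equation}\label{eq:peak}
Y(t)\le CY_j\max\{1,(\tau_j/t)^{5/4}\}\qquad\text{for all }t .
\end{equation}
Then $c\,I_{\tau_j}[\av E_t]\le I_{\tau_j}[t\av{R-\kappa}_t]+o(\tau_jY_j)$.
\end{lemma}

\begin{proof}
Integrate \eqref{eq:test}, with $\tau=\tau_j$, against $\eta^{20}K(\cdot,\tau_j)\,dx$, and divide by $\tau_jY_j$. Use the variable $s=t/\tau_j$. By \eqref{eq:crude}, \eqref{eq:compare} and \eqref{eq:peak}, the integrand on the right and the negative part of the one on the left are at most $C\min\{s^{-7/8},s^{-9/8}\}$, which is integrable. It therefore suffices to consider $t\asymp\tau_j$.

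There, replacing the weight by $\psi_t$ and $\cN$ by $\overline\cN$ costs $o(1)$ times the weighted integral of $|\cN|+\rho+t$. By \eqref{eq:crude}, $|\cN|\le\cN+C(E+\rho)$. Thus all the terms $o(1)|\cN|$ only multiply the integral of $\cN$ by $1-o(1)$, up to $o(\tau_jY_j)$. By \eqref{eq:gain}, the integral over $x$ on the left is at least
\[
c\big(\av E_t-\Lambda^{-3}\av E_{\Lambda^2t}\big)-o(\tau_jY_j).
\]
Since $\omega(s/\Lambda^2)\le\Lambda^{5/2}\omega(s)$ and $\Lambda\ge4$, after integration in $t$ the second term takes away at most half of the first.
\end{proof}

\begin{lemma}\label{lem:bounded}
The function $Y$ is bounded.
\end{lemma}

\begin{proof}
Suppose not. Let $\tau_j$ maximize $Y(t)\min\{1,(jt)^{5/4}\}$ up to a factor two. Then $Y_j=Y(\tau_j)\to\infty$, $\tau_j\to0$, and \eqref{eq:peak} holds. We will show that $Y(\tau_j)=o(Y_j)$.

By \eqref{eq:flow} and \eqref{eq:slow}, differentiation under the integral gives $\frac d{dt}\av{R-\kappa}_t\ge-Ct^{-3/4}Y(t)$. For every fixed $t'$ and all $t<t'$, it follows that
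\[
\av{R-\kappa}_t\le C(t')+CY_j\big(t'^{1/4}+\tau_j^{5/4}/t\big).
\]
As $t'$ is arbitrarily small, Lemma \ref{lem:average} gives $I_{\tau_j}[\av E_t]=o(\tau_jY_j)$. Hence
\begin{equation}\label{eq:small}
\av E_t=o(\tau_jY_j),\qquad\av R_t\le o(Y_j)\qquad\text{for }t\asymp\tau_j .
\end{equation}

Next we bound the negative part of $R$ at a time $s\in[\tau_j/2,\tau_j]$. All errors are measured in $L^1(\psi_s\,dx)$. Fix a small $\lambda>0$ and apply \eqref{eq:test} with $\tau=\lambda\tau_j$. By \eqref{eq:crude}, \eqref{eq:small} and dominated convergence, the negative part of $\tau^{-1}I_\tau[tR]$ is $o(Y_j)$. By \eqref{eq:compare} and \eqref{eq:peak}, restricting the integral to $\lambda^{20}\tau_j\le t\le\tau_j$ costs $C\lambda^{1/4}Y_j$.

Let $\mathcal P$ be the positive operator that averages, around each point $x$, against the heat kernel at time $s$ of the constant metric $g(x)$. It is bounded on $L^1(\psi_s\,dx)$. For $t\asymp s$, its kernel differs by $o(1)s^{-3/2}e^{-|x-y|/\sqrt s}$ from the fundamental solution of $\partial_t-g_t^{ij}\partial_i\partial_j$ between the times $t$ and $t+s$. Since $R$ is a supersolution, $\mathcal PR(\cdot,t)\le R(\cdot,t+s)$ up to $o(Y_j)$. Furthermore, $R(\cdot,t+s)-R(\cdot,s)$ has norm at most $CY_jt/\tau_j$, which integrates against $\omega(t/\tau)\,dt/\tau$ to at most $C\lambda^{1/4}Y_j$. Applying $\mathcal P$ to the restricted integral, we obtain
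\[
\av{R_-}_s\le\big(C\lambda^{1/4}+o(1)\big)Y_j .
\]
Since $\lambda$ is arbitrary, \eqref{eq:small} gives $\av{|R|}_s=o(Y_j)$. Finally, interior estimates for \eqref{eq:flow} and Lemma \ref{lem:deturck} show that
\[
\av\rho_{\tau_j}\le C\int_{\tau_j/2}^{\tau_j}\av{|R|}_s\,ds+C\av E_{\tau_j}=o(\tau_jY_j).
\]
This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By Lemma \ref{lem:bounded}, we may take $Y_j=1$ in Lemma \ref{lem:average}. So for every $\eta$ and every positive adjoint solution $\tilde K$ defined for small times,
\begin{equation}\label{eq:initial}
\limsup_{s\to0}\int(R-\kappa)\,\eta^{20}\tilde K\,dx\,\Big|_{s}\ge0 .
\end{equation}
Fix one solution $K$, a compact neighborhood $A'\subset U$ of $A$, and $\eta$ equal to one near $A'$. Let $\Sigma$ be the support of $\partial\eta$. Lemma \ref{lem:bounded}, applied to a larger cutoff, shows that $\int_\Sigma|R|K\,dx$ is bounded in time.

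Given a small $t$ and a smooth function $0\le\zeta_0\le1$ supported in $A'$, let $\tilde K=\zeta K$ be the adjoint solution on $(0,t]$ with $\zeta(\cdot,t)=\zeta_0+t^N$. The function $\zeta$ solves a backward parabolic equation with no zeroth-order term and with drift at most $Cs^{-1/2}$. Fix a smooth $0\le\chi\le1$, equal to one on $A'$ and to zero near $\Sigma$. Then $2(\chi+t^{1/4})^{4N}\exp\big(C_N(1-\sqrt{s/t})\big)$ is an upper barrier. With interior estimates, we get $\zeta+\sqrt s\,|\partial\zeta|\le C_Nt^N$ on $\Sigma$. Therefore
\[
\frac d{ds}\int(R-\kappa)\eta^{20}\tilde K\,dx\ge-C\int_\Sigma|R-\kappa|\big(s^{-1/2}\tilde K+|\partial\tilde K|\big)dx\ge-C_Nt^Ns^{-1/2}.
\]
By \eqref{eq:initial}, $\int(R-\kappa)\zeta_0K\,dx\ge-C_Nt^{N-1}$ at time $t$, uniformly in $\zeta_0$. Hence $\int_{A'}(R-\kappa)_-K\,dx\le C_Nt^{N-1}$. Since $K\ge ct$, $|\partial R|\le Ct^{-3/2}$ and $N$ is arbitrary, the pointwise bound follows.
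\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (H), and let $\tilde g_t$ be the flow on a closed manifold as in (RF). Take $x_0\in A$ and $\kappa<f(x_0)$. A change of background metric changes $\tilde g_t$ by diffeomorphisms that tend uniformly to the identity, so we may suppose that the background is $\delta$ on $U$. Then $\tilde g_t$ and $g_t$ solve the same system in $U$, with the same initial data. By locality of the flow, their difference tends to zero in $C^2_{\rm loc}(U)$; see \cite{Bur19}, or apply the $L^2$ lemma of \cite{DSS22} with an exponential weight. By Proposition \ref{prop:local}, $R_{\tilde g_t}\ge\kappa-o(1)$ uniformly near $x_0$. Compactness of $A$ and continuity of $f$ give (RF).

The flow itself provides the metrics required in (A). Finally, assume (A). By exhaustion and cutoff, $g$ is a uniform limit on $M$ of smooth metrics $g_j$ with $(R_{g_j}-f)_-\to0$ locally uniformly. They satisfy a uniform Euclidean isoperimetric inequality, and each satisfies (H) with lower bound $R_{g_j}$ \cite[Theorem 5.5]{FGP26}. Under these hypotheses, \cite[Theorem 1.2]{FGP26} states that the limit satisfies (H) with lower bound $f$.
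\end{proof}

\section{Final remarks}

Condition (H) is phrased in terms of global flows, and its localization is left open in \cite{FGP26}. The proof above shows that it is a local property. If every point of $M$ has a neighborhood that embeds, by a smooth isometry, in a $3$-manifold satisfying (H) with the same lower bound, then $M$ satisfies (RF), and hence (H). Moreover, (RF) follows on any continuous Riemannian $3$-manifold, closed ones included, on which the conclusions of Lemma \ref{lem:radius} hold near each point.

The exponent $5/4$ in $\omega$ has little room. It must exceed $1$, so that small scales dominate $I_\tau[tR]$. It must be less than $3/2$, so that the terms with $V$ in \eqref{eq:TN} have the right sign. This balance is specific to the IMCF, while the isocapacitary masses are tied to the whole family of $p$-Hawking masses \cite{BFM23}.

\begin{question}
For $1<p<3$, does the monotonicity of the $p$-Hawking mass imply \textup{(A)}?
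\end{question}

Gromov \cite{Gro14} proposed another condition that involves $g$ alone, namely the absence of small strictly mean-convex cubes with acute dihedral angles.

\begin{question}
Is this condition equivalent to those of Definition \ref{def} with $f=0$?
\end{question}

\end{document}
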